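\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wtO}{\widetilde{O}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\est}{\mathrm{est}}
\newcommand{\med}{\mathrm{med}}
\newcommand{\Vote}{\mathrm{Vote}}
\newcommand{\List}{\mathrm{List}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\GH}{\textsc{Gap-Hamming}}
\newcommand{\Recover}{\textsc{Recover}}
\newcommand{\Evaluate}{\textsc{Evaluate}}

\title{Multi-pass Pseudo-deterministic Streaming: The Exponent is $2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

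\begin{document}
\maketitle

\begin{abstract}
A randomized algorithm is pseudo-deterministic if each input has one output that the algorithm returns with high probability. The $\ell_2$ norm and the number of distinct elements of a stream over $[n]$ can be estimated in polylogarithmic space, but doing so pseudo-deterministically in one pass takes $\Omega(n)$ bits. A conjecture of G\"o\"os, Harms, Riazanov, Sofronova, Sokolov and Yuan on the Gap-Hamming problem would imply that the product of passes and space is $\Omega(n)$ for any number of passes.

We disprove this conjecture and find the true exponent. Both quantities can be $(1+\eps)$-approximated pseudo-deterministically in turnstile streams with $n^{o(1)}$ passes and $n^{2/3+o(1)}$ bits. This matches a recent $\Omega(n^{2/3})$ lower bound, and passes can be traded for space at the optimal rate down to $n^{1/3+o(1)}$ bits. The pseudo-deterministic communication complexity of Gap-Hamming is likewise $n^{2/3+o(1)}$, and the upper bound holds for every promise problem of constant randomized cost.

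Our algorithms take the seeds of an ordinary sketch from an encoding of the exact answer. Whenever these seeds mislead the sketch, the exact answer can be decoded from the sketch's errors.
\end{abstract}

\section{Introduction}

Estimating the $\ell_2$ norm of a vector and counting distinct elements are the standard examples of the power of randomness in streaming. Both have randomized algorithms with polylogarithmic space, and both need linear space deterministically \cite{AMS}. The randomized algorithms have a drawback: two executions on one stream usually report different numbers.

To see the difficulty in removing it, suppose we only want to say ``small'' when $\|x\|_2^2\le\tau$ and ``large'' when $\|x\|_2^2\ge 2\tau$. In between either answer is allowed, but independent executions have to agree. An algorithm with this property is \emph{pseudo-deterministic} \cite{GG}. It must draw a boundary somewhere in the set of inputs, and it must place every input on the correct side, however close to the boundary that input lies. Comparing a sketch with $1.5\tau$ does not achieve this.

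Goldwasser, Grossman, Mohanty and Woodruff \cite{GGMW} began the study of such algorithms in streams. They showed that a pseudo-deterministic linear sketch for the $\ell_2$ norm has dimension $\Omega(n)$, and they asked about general streaming algorithms and about multiple passes. For one pass the answer is now known to be $\Omega(n)$ bits \cite{CCPV}. For many passes, the best lower bound on passes times space is $\Omega(n^{2/3})$ \cite{DGH}, and a conjecture of G\"o\"os et al.\ \cite{GHR} would raise it to $\Omega(n)$. In that case randomness would be essentially useless for these tasks. This leaves the following question.

\begin{center}
\emph{What does a reproducible estimate cost when the stream can be read many times?}
\end{center}

\subsection{Our Contributions}

We show that the known lower bound is the truth, up to a factor $n^{o(1)}$.

\subsubsection{Streaming}

The input is a turnstile stream defining a vector $x\in\Z^n$ with entries bounded by $\poly(n)$. We write $\|x\|_0$ for the number of nonzero entries, which in an insertion-only stream is the number of distinct elements.

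\begin{theorem}\label{thm:stream}
Fix $\eps,\eta>0$. For every $S$ with $n^{1/3}\le S\le n^{2/3}$, there are pseudo-deterministic algorithms that approximate $\|x\|_2$ and $\|x\|_0$ within a factor $1+\eps$, using $O(Sn^{\eta})$ bits of space and $O(n^{2/3+\eta}/S)$ passes.
\end{theorem}

Together with the lower bound of \cite{DGH}, this gives the exponent.

\begin{corollary}\label{cor:tight}
Fix $\eps>0$. The least product of passes and space with which $\|x\|_2$ can be pseudo-deterministically approximated within a factor $1+\eps$ is $n^{2/3+o(1)}$. The same holds for $\|x\|_0$.
\end{corollary}

\subsubsection{Communication}

In \GH, Alice and Bob hold $n$-bit strings and must distinguish Hamming distance at most $\kappa n$ from at least $(1-\kappa)n$, for a constant $0<\kappa<1/2$. A pseudo-deterministic protocol for a partial function is a bounded-error protocol for some total function extending it. G\"o\"os et al.\ \cite{GHR} conjectured that such a protocol for \GH\ needs $\Omega(n)$ bits. The conjecture is false.

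\begin{theorem}\label{thm:comm}
The pseudo-deterministic communication complexity of \GH\ is $n^{2/3+o(1)}$. The upper bound holds for every partial Boolean function on $\{0,1\}^n\times\{0,1\}^n$ that has a public-coin protocol of constant cost.
\end{theorem}

\paragraph{Techniques}
Let $t$ be the quantity to be estimated. Split its exact computation into $T$ sums of $n/T$ terms, and encode these sums as a low-degree polynomial $f$. One value of $f$ costs $n/T$ linear measurements of $x$, while all of $f$ costs about $n$. Now run the usual estimator on seeds read from the values of $f$, and take the median. This median is a deterministic function of $x$. If it is far from $t$, then the estimator distinguishes these seeds from random ones, and a reconstruction argument recovers all of $f$ from a few of its values. So either the median is accurate, or we can learn $f$ cheaply.

We cannot simply compare this median with a threshold, since the median, the threshold and $t$ may all be close together. We use about $T$ thresholds, each of which brings in one more piece of $f$. They are arranged so that a threshold close to $t$ matters only if an earlier median was inaccurate, and then the earlier pieces are known. Thresholds at spacing $1/T$ need estimators with $T^2$ measurements. Balancing $T^2$ against $n/T$ suggests the cost $n^{2/3}$.

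The main obstacle is that an input can place all $T$ medians at their own thresholds. Resolving every comparison would then cost $T^3=n$. We therefore encode the sums that resolve these comparisons as further polynomials, and mix them into later seeds. This is delicate, because the new polynomials cannot even be evaluated until the old ones are known. We bring them in only after \emph{two} medians have landed at two different thresholds. One of the two is inaccurate, whatever $t$ is, and it reveals what we need. As a result, all but the last few hard comparisons are resolved by polynomials that we have already recovered.

\subsection{Related work}

Of the problems left open in \cite{GGMW}, approximate counting was settled by Grossman, Gupta and Sellke \cite{GGS}; see also \cite{BKKS}. Chen, Chakraborty, Pavan and Vinodchandran \cite{CCPV} proved the one-pass $\Omega(n)$ bounds for distinct elements and the second moment, by proving the conjecture of \cite{GHR} for one-way protocols. They list as open whether interaction allows $o(n)$ bits.

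For interactive models, Gavinsky \cite{Gav} proved an $\Omega(\sqrt n)$ bound for approximate majority in parity decision trees. It was lifted to communication in \cite{GHR} and strengthened by Watson \cite{Wat}. For \GH\ itself, Blondal et al.\ \cite{BHH} proved $\Omega(\log\log n)$, and Dahiya et al.\ \cite{DGH} proved $\Omega(n^{2/3})$. All lower bounds in this paper come from \cite{DGH}. Our contribution is the upper bound.

Two of our ingredients are borrowed. The polynomial encoding of sums is that of Aaronson and Wigderson \cite{AW}, which is also the basis of annotated data streams \cite{CCMT}. There a prover supplies the polynomial, and here there is no prover. Lemma~\ref{lem:recover} adapts the Reed--Muller generators of Ta-Shma, Zuckerman and Safra \cite{TZS} and Shaltiel and Umans \cite{SU}, with reconstruction viewed as learning as in \cite{IW}. The idea of building a generator from the computation being performed, so that its failure speeds up that computation, appears in Chen and Tell \cite{CT}. It was applied to pseudo-determinism by Chen, Lu, Oliveira, Ren and Santhanam \cite{CLORS}.

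\subsection{Open Problems}

\paragraph{Few passes:} Is space $n^{2/3+\eta}$ possible with a number of passes that depends only on $\eta$ and $\eps$?

\paragraph{Small space:} Our algorithm stores about $n^{1/3}$ numbers. Does the tradeoff continue below this amount of space?

\subsection{Table of complexities}

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|c|c|}
\hline
 & & & \multicolumn{2}{c|}{\textbf{Pseudo-deterministic}}\\ \cline{4-5}
\textbf{Problem} & \textbf{Randomized} & \textbf{Deterministic} & one pass / one-way & unrestricted\\ \hline
$\ell_2$ norm & $\wtO(1)$ & $\widetilde\Theta(n)$ & $\widetilde\Theta(n)$ & $n^{2/3+o(1)}$\\ \hline
Distinct elements & $\wtO(1)$ & $\widetilde\Theta(n)$ & $\widetilde\Theta(n)$ & $n^{2/3+o(1)}$\\ \hline
\GH & $O(1)$ & $\Theta(n)$ & $\Theta(n)$ & $n^{2/3+o(1)}$\\ \hline
\end{tabular}
\caption{Passes times space, or public-coin communication. The upper bounds in the last column are proved here.}
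\end{table}

\section{Preliminaries}

An algorithm is \emph{pseudo-deterministic} if for every input there is a valid output that it returns with probability at least $2/3$. The space of a streaming algorithm is the number of bits it keeps between updates, including stored random bits. As in the lower bounds, local computation is unrestricted. The notation $\wtO$ hides powers of $\log n$, and $n$ is always sufficiently large.

\subsection{Sums and statistics}

Fix a polynomial $\phi\in\Z[y_1,\dots,y_m]$ of degree $D\ge1$ with $\phi(0)=0$. We assume that $m$, $D$ and the bit length of its coefficients are $\wtO(1)$. For the $\ell_2$ norm it will be $\phi(y)=y^2$.

A \emph{sum of length $s$} is an expression $\sum_{k=1}^s\phi(A_kx)$ with $A_k\in\Z^{m\times n}$. The matrices are its \emph{description}, and the resulting integer is its \emph{value}. A sum can be lengthened by adding zero matrices. Our algorithm touches $x$ only by asking for values of sums, in adaptive rounds.

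\begin{definition}\label{def:stat}
A statistic $t=t(x)\in[0,3]$ is \emph{samplable} if the following hold for some constant $c_0$ and some $\ell=\Theta(\log n)$, with all matrix entries bounded by $\poly(n)$.
\begin{enumerate}
\item $t$ is a function of the value of one fixed sum of length $\wtO(n)$.
\item For each $\delta\in[1/n,1]$ and each seed $u\in\{0,1\}^\ell$ there is a sum $Y_\delta(u)$ of length at most $c_0/\delta^2$, and a function $\est_\delta(u)$ of its value, such that for every $x$,
\[\Pr_u\big[|\est_\delta(u)-t|>\delta/4\big]\le 1/100 .\]
\end{enumerate}
\end{definition}

The median over $\ell^2$ random seeds is within $\delta/4$ of $t$, except with probability $n^{-\omega(1)}$. All our results follow from the next theorem.

\begin{theorem}\label{thm:main}
Let $t$ be samplable, and fix constants $0\le t_0<t_1\le2$ and $\eta>0$. There is a total Boolean function $\Phi$ with $\Phi(x)=0$ when $t\le t_0$ and $\Phi(x)=1$ when $t\ge t_1$, and a randomized algorithm that computes $\Phi(x)$ with probability at least $1-1/n$ on every $x$. The algorithm asks for $O(n^{1/3+\eta})$ sums of total length $O(n^{2/3+\eta})$. Its number of rounds, its number of random bits, and the bit length of its matrix entries are $O(n^\eta)$.
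\end{theorem}

\subsection{Parameters and tables}

Let $G$ and $b$ be positive integer constants. We will choose $G$ first and $b$ much larger. Put
\[
L=Gb,\qquad h=\lceil n^{1/(3L)}\rceil,\qquad \lambda=Dh,\qquad
\Delta_i=\frac{t_1-t_0}{2\,(20G\lambda)^{i}}\quad(0\le i\le L).
\]
Thus $h^L=\Theta(n^{1/3})$ and $\Delta_i^{-2}=\wtO(h^{2i})$. The constants hidden in $O$ and $\wtO$ may depend on $L$. A quantity is \emph{small} if it is at most $h^{C}$, where $C$ depends on $G$ but \emph{not} on $b$. In particular $\wtO(1)$ is small. A procedure is \emph{cheap} if it uses a small number of rounds and random bits and, up to small factors, asks for at most $h^L$ sums of total length at most $h^{2L+b}$.

\begin{definition}
A \emph{table} in $M\le L$ variables is a tuple of integer polynomials of degree less than $\lambda$ in each variable. Its \emph{width} is the number of polynomials, and an empty tuple is read as the single polynomial $0$. An algorithm \emph{knows} a table if it has its coefficients. It has \emph{access of length $s$} if, for each polynomial in the table and each integer point, it can describe a sum of length at most $s$ whose value is that evaluation.
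\end{definition}

A table is determined by its values on $\{0,\dots,\lambda-1\}^M$. If $M\ge1$, it is also determined by its \emph{slices} $f_1,\dots,f_\lambda$, where $f_j$ is obtained by setting the last variable to $j-1$.

\begin{lemma}[Packing, as in \cite{AW}]\label{lem:pack}
A list of at most $rh^M$ sums of length at most $s$ defines a table of width $r$ in $M$ variables that determines their values. Their descriptions give access of length $s$ to this table.
\end{lemma}

\begin{proof}
It is enough to treat $r=1$. Pad the list, index it by $j\in\{0,\dots,h-1\}^M$, and let $A_{j,k}$ be the matrices. Let $\widehat A_k(y)$ be the matrix polynomial of individual degree less than $h$ with $\widehat A_k(j)=A_{j,k}$. Its coefficients become integers when multiplied by $H=((h-1)!)^M$. Define
\[f(y)=\sum_{k=1}^s\phi\big(H\widehat A_k(y)x\big).\]
This is an integer polynomial of individual degree less than $Dh$, and each evaluation is a sum of length $s$. If $\phi$ is homogeneous, then $f(j)$ is $H^D$ times the value of the $j$th sum.

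We may always assume that $\phi$ is homogeneous. Append a coordinate equal to $1$ to $x$, homogenize $\phi$ with one more variable, and add to each matrix in Definition~\ref{def:stat} a row that selects the new coordinate. No value changes.
\end{proof}

Every table below arises from the sums of Definition~\ref{def:stat} by $O(L)$ nested operations of packing, slicing and evaluating at points with coordinates at most $2\lambda\ell^6$. Each operation adds $O(h\log n)$ bits to the matrix entries. Hence all entries, values and coefficients have $O(\lambda\log n)$ bits.

\section{Recovering a Table from an Inaccurate Median}

\begin{lemma}\label{lem:recover}
Let $f$ be a table of small width $r$ in $M$ variables, with coefficients of $O(\lambda\log n)$ bits, and let $\delta\in[1/n,1]$. There is a weighted list of $\wtO(rh^{M+2})$ seeds, determined by $f$, with the following property. Let $\med_\delta(f)$ be the weighted median of $\est_\delta(u)$ over this list. Given access to $f$, a procedure $\Recover(f,\delta)$ outputs a table or $\bot$, and with probability at least $1-n^{-5}$:
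\begin{enumerate}
\item if it outputs a table, that table is $f$;
\item if $|\med_\delta(f)-t|>\delta$, it does not output $\bot$.
\end{enumerate}
It uses a small number of rounds, random bits and evaluations of $f$. Up to a small factor, it asks for at most $h^M$ sums $Y_\delta(u)$.
\end{lemma}

The table may depend on $x$ in any way. We call $f$ \emph{accurate} if $|\med_\delta(f)-t|\le\delta$.

\paragraph{Proof Overview:}
Each seed is formed from the values of $f$ along a short arithmetic progression, modulo a prime. An inaccurate median lets us predict the next value of a progression, weakly. We then sweep a flat through the domain, list-decoding each new position of the flat and using a few evaluations of $f$ to choose among the candidates.

\begin{proof}
\textbf{The seeds.}
Let $q=\lambda\ell^6$, let $\calP$ be the set of primes in $[q,2q]$, and let $\alpha=1/(20\ell)$. For each $p\in\calP$ fix a code $E:\F_p^r\to\{0,1\}^\Lambda$ with $\Lambda=\wtO(r)$ and
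\[\big|\E_{z\in[\Lambda]}(-1)^{E(v)_z+E(v')_z}\big|\le\alpha^2/2\qquad\text{for }v\ne v'.\]
A random code has this property. Choose, in turn and uniformly, $p\in\calP$, $\xi\in\F_p$, $y\in\F_p^M$ and $z\in[\Lambda]$. Put $a=(1,\xi,\dots,\xi^{M-1})$, reduce $f$ modulo $p$, and form the seed
\[u=\big(E(f(y+a))_z,\ E(f(y+2a))_z,\ \dots,\ E(f(y+\ell a))_z\big).\]
Let $\med_\delta(f)$ be the least $\mu$ with $\Pr[\est_\delta(u)\le\mu]\ge1/2$. If $M=0$, then \Recover\ simply evaluates $f$. So assume $M\ge1$.

\smallskip\noindent\textbf{The predictor.}
Compute $\tilde t$ within $\delta/4$ of $t$, and let $B(u)$ be the indicator of $|\est_\delta(u)-\tilde t|>\delta/2$. The mean of $B$ on uniform seeds is at most $1/100$. If $f$ is not accurate, its mean on our seeds is at least $1/2$.

For $\sigma\in\{0,1\}^i$, let $\pi(\sigma)$ be the mean of $B$ over seeds with prefix $\sigma$, and let $d(\sigma)=(\pi(\sigma0)-\pi(\sigma1))/2$. For every seed $u$,
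\begin{equation}\label{eq:hybrid}
B(u)-\pi(\emptyset)=\sum_{i=1}^\ell(-1)^{u_i}d(u_1\cdots u_{i-1}).
\end{equation}
Sample $\ell^4$ strings once, and define $\tilde d$ like $d$, but completing each prefix only with the suffixes of these strings. By Hoeffding's inequality and a union bound, $|\tilde d-d|\le\alpha$ on all prefixes, except with probability $n^{-\omega(1)}$. One value of $\tilde d$ takes $2\ell^4$ sums.

For a prime $p$, a direction $a$ and a point $y$, let $\List_a(y)$ be the set of $v\in\F_p^r$ such that, for some $i\in[\ell]$,
\[
\E_z\Big[(-1)^{E(v)_z}\,\tilde d\big(E(f(y-(i-1)a))_z,\dots,E(f(y-a))_z\big)\Big]\ge\alpha .
\]
Given $f(y-a),\dots,f(y-(\ell-1)a)$, this set can be computed with $\wtO(r)$ sums. If $K$ vectors qualify for the same $i$, then Cauchy--Schwarz gives $K\alpha\le\sqrt{K+K^2\alpha^2/2}$, so $K\le2/\alpha^2$. Hence $|\List_a(y)|\le800\ell^3$.

Call $y$ \emph{predictable} along $a$ if $f(y)\in\List_a(y)$. Call $\xi$ \emph{good} if at least a $1/(8\ell)$ fraction of points are predictable along its direction. Call $p$ \emph{good} if at least $1/8$ of all $\xi\in\F_p$ are good.

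\begin{claim}\label{cl:good}
If $f$ is not accurate, then at least $1/8$ of the primes in $\calP$ are good.
\end{claim}

\begin{proof}
With probability at least $3/8$ over $(p,\xi,y)$ we have $\E_zB(u)\ge1/8$. For such a triple, the left side of \eqref{eq:hybrid} has mean at least $1/10$ over $z$. Some term on the right therefore has mean at least $2\alpha$, and so one of $y+a,\dots,y+\ell a$ is predictable. With probability at least $1/4$ over $(p,\xi)$, this holds for at least $1/8$ of the points $y$, and then $\xi$ is good. Averaging once more gives the claim.
\end{proof}

\noindent\textbf{One attempt modulo $p$.}
Choose $\xi_1,\dots,\xi_M$ at random, and give up unless they are distinct. Their directions $a_1,\dots,a_M$ form a basis of $\F_p^M$. Choose a uniformly random affine map $P:\F_p^2\to\F_p^M$. For $j\in[M]$ and $k=(k_j,\dots,k_M)$ define
\[
f_{j,k}(w,k_1,\dots,k_{j-1})=f\Big(P(w)+\sum_{i=1}^Mk_ia_i\Big).
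\]
This is a tuple of polynomials on $\F_p^{j+1}$ of total degree at most $\lambda L$. Two distinct such tuples agree on at most a fraction $\zeta=L/\ell^6$ of their domain.

Write $I=\{0,\dots,\ell-1\}$. Read $f_{1,k}$ for all $k\in I^M$, using $\ell^Mp^2$ evaluations of $f$. Then perform stages $j=1,\dots,M$. Stage $j$ starts with $f_{j,k}$ known for $k\in I^{M-j+1}$. For each $(k_{j+1},\dots,k_M)\in I^{M-j}$, it finds $f_{j,k}$ for $k_j=\ell,\dots,p-1$ in order, as follows.
\begin{enumerate}
\item Use the preceding values of $k_j$ to compute $\List_{a_j}$ at every point of the domain of $f_{j,k}$.
\item Take as candidates all tuples of total degree at most $\lambda L$ whose value is in the list on at least a $1/(16\ell)$ fraction of the domain.
\item Evaluate $f$ at $\ell$ random points of the domain, and keep the candidate that agrees at all of them. Give up if there is not exactly one.
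\end{enumerate}
Stage $j$ supplies the starting data of stage $j+1$, and stage $M$ supplies all values of $f$ modulo $p$. Accept the result if it has individual degree less than $\lambda$ and agrees with $f$ at $\ell$ fresh random points. A wrong result is accepted with probability at most $\zeta^\ell=n^{-\omega(1)}$.

\begin{claim}\label{cl:attempt}
If $p$ is good, an attempt finds $f$ modulo $p$ with probability at least $16^{-L}/2$.
\end{claim}

\begin{proof}
With probability at least $16^{-L}$, the $\xi_j$ are distinct and good. Assume this, and fix one of the at most $M\ell^Mp$ pairs $(j,k)$ to be decoded. The fraction of predictable points in its domain is an average, over $w\in\F_p^2$, of pairwise independent $[0,1]$-valued variables with mean at least $1/(8\ell)$. By Chebyshev's inequality it is below $1/(16\ell)$ with probability at most $32\ell/p^2$. So with probability $1-o(1)$, the true tuple is a candidate at every step whose predecessors were decoded correctly.

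There are fewer than $K=25600\ell^4$ candidates. Otherwise, by inclusion--exclusion, $K$ of them would use on average at least $K/(16\ell)-K^2\zeta/2>800\ell^3$ distinct listed values per point. Thus all false candidates are rejected, except with probability $n^{-\omega(1)}$.
\end{proof}

\Recover\ makes $\ell^2$ attempts for each prime. If fewer than $1/8$ of the primes have an accepted result, it outputs $\bot$. Otherwise the product of these primes is $2^{\Omega(q)}$, which far exceeds the coefficients of $f$, and it outputs the table given by the Chinese remainder theorem. Claims~\ref{cl:good} and~\ref{cl:attempt} give correctness.

An attempt uses $\wtO(h)$ rounds, $\wtO(h^2)$ evaluations of $f$, and $\wtO(h^{M+2})$ lists. There are $\wtO(h)$ attempts, which gives the stated costs.
\end{proof}

\section{A Pseudo-deterministic Threshold}

In this section we prove Theorem~\ref{thm:main}.

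\paragraph{Proof Overview:}
For a table $f$ in $L-i$ variables and a real number $\theta$, we define a bit called a \emph{vote at level $i$}. It is a deterministic function of $f$ and $x$. The vote is \emph{wrong} if
\[
\text{it is $0$ and }t\ge\theta+\Delta_i,\qquad\text{or}\qquad\text{it is $1$ and }t\le\theta-\Delta_i .
\]
We show that the vote can always be computed cheaply, and that when it is wrong we also obtain $f$. Applied to a table that determines $t$, this lets us detect and correct every wrong vote.

A vote is built from $\lambda$ pairs of votes on the slices of $f$. We can afford to evaluate only a constant number of these recursively. The others will be either irrelevant or determined by \emph{certificates}, which are tables that pack the sums on which they depend. Certificates are voted on in turn. Their sums get shorter from one generation to the next, so the process stops after $G$ generations.

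\subsection{Defining the votes}

For $0\le g\le G$ let $L_g=L-gb$. Let $s_0=\wtO(h^{2L})$ be large enough that the sum in Definition~\ref{def:stat}(1) splits into $h^L$ sums of length at most $s_0$. For $g\ge1$ let $s_g=\lceil c_0\Delta_{L_{g-1}}^{-2}\rceil=\wtO(h^{2L_g+2b})$. Then
\begin{equation}\label{eq:lengths}
s_g=\wtO(h^{2L}),\qquad\text{and}\qquad h^{L-i}s_g=\wtO(h^{2L+b})\quad\text{for }i\ge L_g .
\end{equation}
For $g\ge1$, the second bound holds because $(L-L_g)+2L_g+2b\le2L+b$.

For a level $i$ and a \emph{generation} $\gamma<G$, we define the bit $\Vote_{i,\gamma}(f,\theta)$ together with a list of sums $\calQ_{i,\gamma}(f,\theta)$. Each sum in the list is assigned a generation in $\{\gamma+1,\dots,G\}$. The definition is by downward induction on $i$, and it maintains three properties.
\begin{enumerate}
\item[(Q1)] A sum of generation $g$ has length at most $s_g$. The number of sums of each generation depends only on $i$, $\gamma$ and the width of $f$.
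\item[(Q2)] The descriptions of the sums of generation $g$ are determined by $f$, $\theta$ and the values of the sums of smaller generation.
\item[(Q3)] The vote is determined by $f$, $\theta$ and the values of all the sums.
\end{enumerate}
If $i\ge L_\gamma$, the vote is $0$ and the list is empty. Otherwise let $\delta=\Delta_{i+1}$, and let $\Gamma$ be the largest $g$ with $i<L_g$. Note that $\gamma\le\Gamma<G$.

\paragraph{Steps.}
The vote has \emph{blocks} $j=1,\dots,\lambda$, and block $j$ consists of the \emph{steps} $(j,\gamma),\dots,(j,\Gamma)$. Number all steps in this order as $\nu=1,\dots,N$, where $N\le G\lambda$. Step $\nu$ has two \emph{centers} $\theta^\pm_\nu=\theta\pm10\nu\delta$. Its two \emph{windows} are the closed intervals of radius $2\delta$ around them.

\paragraph{Certificates.}
Let $C_j^\gamma$ be the slice $f_j$, and let $\nu$ be the number of step $(j,\gamma)$. For $\gamma<g\le G$, take the sums of generation $g$ in the two lists $\calQ_{i+1,\gamma}(f_j,\theta^\pm_\nu)$. Pack them into a table $C_j^g$ in $L-i-1$ variables, of the least width that Lemma~\ref{lem:pack} allows. By that lemma and (Q1)--(Q3) at level $i+1$:
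\begin{enumerate}
\item[(C1)] knowing $C_j^\gamma,\dots,C_j^{g-1}$ gives access of length $s_g$ to $C_j^g$;
\item[(C2)] the tables $C_j^\gamma,\dots,C_j^{G}$ determine both bits $\Vote_{i+1,\gamma}(f_j,\theta^\pm_\nu)$.
\end{enumerate}
A \emph{state} is a vector $a=(a_\gamma,\dots,a_\Gamma)$ with entries in $\{0,\dots,\lambda\}$. Its \emph{bundle} $F_a$ is the concatenation, in a fixed order, of all $C_k^g$ with $\gamma\le g\le\Gamma$ and $1\le k\le a_g$.

\paragraph{The vote.}
Start with $a=0$ and $v_0=0$. Step $\nu=(j,g)$ does the following.
\begin{enumerate}
\item If $g=\gamma$, set $a_\gamma=j$ and $T_\nu=f_j$.

If $g>\gamma$, let $c_1<\dots<c_e$ be the blocks declared critical so far. Set $a_g=c_{e-2(g-\gamma)+1}$, where $c_k=0$ for $k\le0$. Let $T_\nu$ be the concatenation of $C_1^g,\dots,C^g_{a_g}$.
\item Let $\mu_\nu=\med_\delta(F_a)$. If $g=\gamma$ and $\mu_\nu$ lies in a window of this step, declare block $j$ \emph{critical}.
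\item Let $w^\pm_\nu=\Vote_{i+1,g}(T_\nu,\theta_\nu^\pm)$, and set
\begin{equation}\label{eq:update}
v_\nu=\begin{cases}
1&\text{if }\mu_\nu>\theta^+_\nu+2\delta,\\
v_{\nu-1}\vee w_\nu^+&\text{if }|\mu_\nu-\theta_\nu^+|\le2\delta,\\
v_{\nu-1}&\text{if }\theta_\nu^-+2\delta<\mu_\nu<\theta_\nu^+-2\delta,\\
v_{\nu-1}\wedge w_\nu^-&\text{if }|\mu_\nu-\theta_\nu^-|\le2\delta,\\
0&\text{if }\mu_\nu<\theta^-_\nu-2\delta.
\end{cases}
\end{equation}
\end{enumerate}
The vote is $v_N$. The entries of the state never decrease. So the tables in the bundle of step $\nu$ are those of step $\nu-1$ together with those of $T_\nu$. The last bundle contains every slice of $f$.

\paragraph{The list of sums.}
The list $\calQ_{i,\gamma}(f,\theta)$ covers every way in which the steps could run. It has three parts.
\begin{enumerate}
\item[(a)] For each $j$ and each $g$ with $\gamma<g\le G$, the sums that evaluate $C_j^g$ on $\{0,\dots,\lambda-1\}^{L-i-1}$. They have generation $g$.
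\item[(b)] For each nonzero state $a$, the sums $Y_\delta(u)$ that define $\med_\delta(F_a)$. They have generation $g+1$, where $g$ is largest with $a_g>0$.
\item[(c)] For each $g$ with $\gamma<g\le\Gamma$, each $0\le k\le\lambda$ and each center $\theta_\nu^\pm$, the list
\[\calQ_{i+1,g}\big((C_1^g,\dots,C_k^g),\theta_\nu^\pm\big).\]
These sums keep their generations, all of which exceed $g$.
\end{enumerate}
In (b) we have $g\le\Gamma$, so $i+1\le L_g$ and the length is at most $s_{g+1}$. The rest of (Q1) is immediate. The values of generation $g$ in (a) determine all $C_j^g$. This gives (Q2): for (a) by (C1), for (b) because a bundle determines its seeds, and for (c) by induction. Finally, (b) determines all the medians, (a) determines the votes on slices by (C2), and (c) determines the other votes $w_\nu^\pm$. This gives (Q3).

\medskip
Let $f^*$ be the table of width $1$ in $L$ variables that packs the $h^L$ pieces of the sum in Definition~\ref{def:stat}(1), and let $\theta^*=(t_0+t_1)/2$. From now on we consider only objects that occur in the definition of $\Vote_{0,0}(f^*,\theta^*)$ and its list.

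\begin{lemma}\label{lem:width}
All these tables and bundles have small width.
\end{lemma}

\begin{proof}
Let $R_g$ be the largest width of a table that is voted on in generation $g$ or has the form $C_j^g$. Slicing preserves width, so $R_0=1$. Suppose that $R=\max_{g'<g}R_{g'}$ is small.

For $\gamma<g$, let $K(\gamma,i)h^{L-i}$ be the largest number of sums of generation $g$ in a list $\calQ_{i,\gamma}$, with $K(\gamma,i)=0$ if no such list occurs. In such a vote, $C_j^g$ has width at most $2K(\gamma,i+1)+1$. There are at most $(\lambda+1)^G$ states, and a bundle that contributes to generation $g$ in part (b) has width at most $G\lambda R$. Counting the three parts gives
\[
K(\gamma,i)\le\wtO\big(K(\gamma,i+1)+1\big)+h^{G+3}R+h^2\max_{\gamma<\gamma'<g}K(\gamma',i+1),
\]
and $K(\gamma,i)=0$ for $i\ge L_\gamma$. Unroll this recurrence. The factor $\wtO(1)$ is incurred at most $L$ times, which is still $\wtO(1)$. The factor $h^2$ is incurred at most $G$ times. So $K$ is small, and hence so is $R_g\le\lambda(2\max K+1)$. There are only $G$ generations, and a bundle has width at most $G\lambda\max_gR_g$.
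\end{proof}

\subsection{Evaluating a vote}

\begin{lemma}\label{lem:eval}
Given access of length $s_\gamma$ to $f$, a cheap procedure \Evaluate\ outputs $\Vote_{i,\gamma}(f,\theta)$, and possibly also $f$. It outputs $f$ whenever the vote is wrong. Its error probability is at most $n^{-5}$ times a small factor.
\end{lemma}

\begin{proof}
If $i\ge L_\gamma$, read all of $f$. This is cheap by \eqref{eq:lengths}. Otherwise proceed in three phases. We analyze them assuming that all randomized subroutines are correct, and count the calls at the end.

\medskip\noindent\textbf{Phase 1: recover whatever can be recovered.}
Call $C_k^g$ \emph{available} if $g=\gamma$ or if $C_k^\gamma,\dots,C_k^{g-1}$ are known. By (C1), we have access to every available table. Run $\Recover(F_a,\delta)$ for every state $a$ whose tables are all available, and repeat until nothing new becomes known. This takes at most $G\lambda+1$ iterations. Afterwards, every bundle of available tables is known or accurate. In the rest of the proof, ``known'' and ``available'' refer to this moment.

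\begin{claim}\label{cl:avail}
At every step of the vote, all tables in the bundle are available. Hence the bundle of every step is known or accurate.
\end{claim}

\begin{proof}
Use induction on the step. Slices are always available. Suppose that $C_k^g$ with $g>\gamma$ enters the bundle when the critical blocks are $c_1<\dots<c_e$. Then $1\le k\le c_{e-2(g-\gamma)+1}$, and in particular $e\ge2$.

Consider the state at step $(c_{e-1},\gamma)$. There $a_\gamma=c_{e-1}\ge k$. Exactly $e-2$ earlier blocks are critical, so for $\gamma<g'<g$,
\[a_{g'}=c_{e-2-2(g'-\gamma)+1}\ge c_{e-2(g-\gamma)+1}\ge k .\]
Thus the bundle of this step contains $C_k^\gamma,\dots,C_k^{g-1}$, and so does the later bundle of step $(c_e,\gamma)$.

The medians of these two bundles lie in windows of different steps, so they differ by at least $6\delta$. One of the bundles is therefore not accurate. By induction it is known, and so $C_k^g$ is available.
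\end{proof}

\noindent\textbf{Phase 2: the known steps.}
Follow the steps for as long as the bundle is known. For a known bundle we have all the seeds, so we compute its median exactly. The medians determine the next state. Let $J\ge0$ be the number of steps completed in this way.

To compute $v_J$, we need one bit $w_\nu^\pm$ for each $\nu\le J$ whose median lies in a window. For a step $(j,g)$ with $g>\gamma$, we get this bit from a recursive call at level $i+1$ and generation $g$.

It remains to handle the steps $(j,\gamma)$ of the critical blocks $c_1<\dots<c_e$ found so far. Each entry $a_g$ with $g>\gamma$ reflects all of these blocks except possibly the last. Hence after step $J$ we have $a_g\ge c_{e-2G}$ for all $\gamma\le g\le\Gamma$. So for every critical block $j$ other than the last $2G$, the tables $C_j^\gamma,\dots,C_j^\Gamma$ are known. For such a block, read $C_j^{\Gamma+1},\dots,C_j^G$ in full, one after another, using (C1). This is cheap by \eqref{eq:lengths}, because $i\ge L_g$ for $g>\Gamma$. Then (C2) gives the bit. For the last $2G$ critical blocks, make recursive calls at level $i+1$ and generation $\gamma$.

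If $J=N$, we now have the vote and all slices of $f$, and we output both the vote and $f$.

\medskip\noindent\textbf{Phase 3: the remaining steps.}
Suppose $J<N$. The bundle of step $J+1$ is not known, and every later bundle contains it. By Claim~\ref{cl:avail},
\begin{equation}\label{eq:acc}
|\mu_\nu-t|\le\delta\qquad\text{for all }\nu>J .
\end{equation}
This holds even though we may be unable to identify the states after step $J+1$. Since $\Delta_i=20G\lambda\delta>(10N+3)\delta$, applying \eqref{eq:acc} and \eqref{eq:update} to $\nu=N$ shows that the vote is not wrong. So we only have to compute it.

Compute $\tilde t$ within $\delta$ of $t$. Then $|\mu_\nu-\tilde t|\le2\delta$ for all $\nu>J$. If $\tilde t$ is more than $4\delta$ from both centers of step $\nu$, then $\mu_\nu$ is outside both windows and on the same side of each as $\tilde t$. In this case $v_\nu$ follows from $v_{\nu-1}$.

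At most one center is within $4\delta$ of $\tilde t$. Suppose that it belongs to a step $\nu>J$. We treat the case of $\theta_\nu^+$; the other case is symmetric, with $0$ and $1$ exchanged. Here $\mu_\nu$ is above the lower window.
\begin{itemize}
\item If $\nu>J+1$, then $\mu_{\nu-1}\ge\theta_\nu^+-6\delta>\theta^+_{\nu-1}+2\delta$. So $v_{\nu-1}=1$, and hence $v_\nu=1$.
\item If $\nu=J+1$, we have identified its state, and we have access to $T_\nu$ by Claim~\ref{cl:avail}. Compute $w_\nu^+$ by a recursive call.

If the call returns $T_\nu$, we have the whole bundle of step $\nu$. We compute $\mu_\nu$ exactly and apply \eqref{eq:update}.

Otherwise $w_\nu^+$ is not wrong. If $w_\nu^+=0$, then $t<\theta^+_\nu+\delta$, so $\mu_\nu$ is not above the upper window. If $w_\nu^+=1$, then $t>\theta_\nu^+-\delta$, so $\mu_\nu$ is not below the upper window. In both cases \eqref{eq:update} gives $v_\nu=v_{\nu-1}\vee w_\nu^+$.
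\end{itemize}
Thus we obtain $v_N$.

\medskip\noindent\textbf{Cost.}
By Lemma~\ref{lem:width} and \eqref{eq:lengths}, one evaluation of a bundle has total length at most $h^{2L}$, up to a small factor. A call to \Recover, an exact median or an estimate of $t$ uses, again up to a small factor, at most $h^{L-i-1}$ sums $Y_\delta(u)$. Each has length $\wtO(h^{2(i+1)})$, and $L+i+1\le2L$. There is a small number of these operations, so the work outside recursive calls is cheap.

A call makes at most $2G+1$ recursive calls in its own generation and at most $G\lambda$ in larger generations. Along a path in the recursion tree there are at most $L$ calls, and the generation increases at most $G$ times. The number of calls is therefore at most
\[(L+1)\,2^L(2G+1)^L(G\lambda)^G,\]
which is small. So the whole procedure is cheap, and a union bound gives the error probability. An execution that exceeds these resource bounds because of an error is stopped.
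\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $V=\Vote_{0,0}(f^*,\theta^*)$. Define $\Phi(x)=1-V$ if this vote is wrong, and $\Phi(x)=V$ otherwise. Since $\theta^*-\Delta_0=t_0$ and $\theta^*+\Delta_0=t_1$, the function $\Phi$ has the required values.

Run \Evaluate. If it returns $f^*$, we know $t$ exactly and can compute $\Phi(x)$. If it does not, the vote is not wrong, and $\Phi(x)=V$.

Finally, $h^{2L+b}=O(n^{2/3+1/(3G)})$, and a small quantity is $O(n^{C/(3Gb)})$ with $C$ depending only on $G$. We may assume $\eta<1$. Choose $G$ with $1/(3G)\le\eta/2$, and then $b$ with $C/(3Gb)\le\eta/2$.
\end{proof}

\section{Pseudo-deterministic Upper Bounds and Their Optimality}

We may assume $\eps\le1$ in the upper bounds. For each statistic, we first show how to distinguish values at most $\tau$ from values at least $(1+\eps)\tau$, for a given $\tau>0$.

\subsection{$\ell_2$-norm estimation}

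Take $\phi(y)=y^2$ and $t=\min\{3,\|x\|_2^2/\tau\}$. The first condition of Definition~\ref{def:stat} is clear. For the second we use the sketch of \cite{AMS}. Let $w=\lceil51200/\delta^2\rceil$, and let the seed specify a $w\times n$ matrix of $4$-wise independent signs, with rows $\sigma_1,\dots,\sigma_w$. Put
\[Y_\delta(u)=\sum_{k=1}^w\langle\sigma_k,x\rangle^2,\qquad \est_\delta(u)=\min\{3,\,Y_\delta(u)/(w\tau)\}.\]
The sum has mean $w\|x\|_2^2$ and variance at most $2w\|x\|_2^4$. So its relative error is at most $\delta/16$ with probability at least $99/100$. In that event $|\est_\delta(u)-t|\le\delta/4$: this is immediate if $\|x\|_2^2\le4\tau$, and otherwise both numbers equal $3$. Theorem~\ref{thm:main} now applies with $t_0=1$ and $t_1=1+\eps$.

\subsection{Distinct elements}

Consider the following test. Choose a random prime $p\in[\log^2n,2\log^2n]$. Sample each coordinate independently with probability $1-2^{-1/\tau}$. Let $a_i$ be uniform in $\{0,\dots,p-1\}$ on sampled coordinates and $0$ elsewhere. Accept if $p\nmid\langle a,x\rangle$.

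A fixed nonzero entry of $x$ is divisible by only an $o(1)$ fraction of these primes. So the test accepts with probability $1-2^{-\|x\|_0/\tau}\pm o(1)$. There are $2^{O(n\log n)}$ inputs. By Hoeffding's inequality and a union bound, as in \cite{New}, we can fix $\lceil n\log^2n\rceil$ tests such that, for every $x$, the fraction $t$ that accept is $1-2^{-\|x\|_0/\tau}\pm o(1)$.

To count accepting tests with a sum, we use modulus amplification \cite{Toda}. Let $k=\lceil3\log n\rceil$ and
\[\phi_p(y)=1-\big(1-y^{(p-1)k}\big)^k.\]
Modulo $p^k$, this is $0$ if $p\mid y$ and $1$ otherwise. Let $e_p$ be the least nonnegative integer that is $1$ modulo $p^k$ and $0$ modulo the $k$th powers of the other primes in the range. Put $\phi=\sum_pe_p\phi_p(y_p)$, with one variable for each prime.

Represent a test $(p,a)$ by the matrix whose row $p$ is $a$ and whose other rows are zero. For any list of $O(n^2)$ tests, the corresponding sum, reduced modulo $p^k$, is the number of accepting tests that use the prime $p$. Hence $t$ is a function of one sum of length $\wtO(n)$. It is estimated by $O(1/\delta^2)$ pairwise independent samples from the fixed tests, whose number we round up to a power of two. So $t$ is samplable, and Theorem~\ref{thm:main} applies with any constants $1/2<t_0<t_1<1-2^{-1-\eps}$.

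\subsection{From thresholds to streaming algorithms}

\begin{proof}[Proof of Theorem~\ref{thm:stream}]
Let $F$ be $\|x\|_2^2$ or $\|x\|_0$. For each $\tau_j=(1+\eps)^j$ with $j=-1,0,\dots,O(\log n)$, we have a total function $\Phi_j$ that is $0$ if $F\le\tau_j$ and $1$ if $F\ge\tau_{j+1}$. Compute all of them, and let $j$ be least with $\Phi_j(x)=0$. If $j=-1$, then $F<1$, and we output $0$. Otherwise $\tau_{j-1}<F<\tau_{j+1}$, and we output $\tau_j$ (its square root for the $\ell_2$ norm). This output is a fixed function of $x$, and we obtain it with probability $1-o(1)$.

Apply Theorem~\ref{thm:main} with $\eta/3$. We store the random bits and the values of all sums asked so far. These determine the next descriptions, which need not be stored. In one pass we maintain $\lceil S\rceil$ of the vectors $A_kx$. After the pass we apply $\phi$ and add the results to the appropriate running totals. A round of total length $T$ takes at most $\lceil T/S\rceil$ passes. Since $n^{1/3}\le S\le n^{2/3}$, the space is $O(Sn^\eta)$ and the number of passes is $O(n^{2/3+\eta}/S)$.
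\end{proof}

\subsection{Communication and tightness}

We use the following result of Dahiya, G\"o\"os, Harms, Hatami, Hatami, Lovett and Yuan.

\begin{theorem}[\cite{DGH}, as stated in \cite{CCPV}]\label{thm:lower}
For every fixed $0<\kappa<1/2$, every total function extending \GH\ has two-way randomized communication complexity $\Omega(n^{2/3})$.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
The upper bound is Theorem~\ref{thm:stream}, since $\eta$ is arbitrary. For the lower bound, let Alice add her string to the stream and let Bob subtract his. Both $\|x\|_2^2$ and $\|x\|_0$ then equal the Hamming distance. If $\kappa$ is small enough in terms of $\eps$, comparing the canonical estimate with a fixed threshold defines a total function extending \GH. A $p$-pass algorithm with space $S$ computes it with $O(pS)$ bits of communication. So $pS=\Omega(n^{2/3})$ by Theorem~\ref{thm:lower}.
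\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
The lower bound is Theorem~\ref{thm:lower}. For the upper bound we use the known embedding of constant-cost problems into Hamming distance (see \cite{GHR}). Take a public-coin protocol of constant cost $c$. By \cite{New}, there are $R=O(n)$ deterministic protocols of cost $c$, of which at least $0.6R$ accept each $1$-input and at most $0.4R$ accept each $0$-input.

List all their accepting rectangles, padding with empty ones to $k=2^cR$. Let $a,a'\in\{0,1\}^k$ indicate the rectangles consistent with Alice's and Bob's inputs. Then $\langle a,a'\rangle$ is the number of accepting protocols, and the vector
\[x=(a,\ \mathbf 1-a,\ 0)-(a',\ 0,\ \mathbf 1-a')\]
satisfies $\|x\|_2^2=2k-2\langle a,a'\rangle$. Its dimension is $O(n)$, and the two cases differ by a constant factor in norm. The players simulate the algorithm of Theorem~\ref{thm:stream} on $x$ and compare its output with a fixed threshold. This computes a total function extending the given one, with $O(n^{2/3+2\eta})$ bits, for every $\eta>0$.
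\end{proof}

\end{document}
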